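\documentclass[12pt]{amsart}
\usepackage{amscd, amssymb}

\newtheorem{tm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}

\newcommand{\proj}{\mathbf P}
\newcommand{\aff}{\mathbf A}
\newcommand{\rarr}{\rightarrow}
\newcommand{\oh}{{\mathcal{O}}}
\newcommand{\X}{{\mathcal{X}}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hilb}{{\rm Hilb}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\pj}{{\rm pr}}
\newcommand{\bpf}{\noindent {\em Proof.} }
\newcommand{\epf}{\qed \vspace{+10pt}}

\begin{document}
\title{Multisingularity Classes in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}

\section{\bf{Introduction}}
We prove that the multisingularity classes of a morphism are
given by universal polynomials, in integral Chow groups and
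over an algebraically closed field $k$ of any characteristic.
Let $f:X\rarr Y$ be a morphism of nonsingular quasi-projective
varieties. Let $\eta=(Q_1,\ldots,Q_r)$ be a sequence of finite
local $k$-algebras. Consider the $r$-tuples of points of $X$ which lie
in one fiber of $f$, and at which the fiber contains subschemes
isomorphic to $\Spec Q_1,\ldots,\Spec Q_r$.
These tuples are counted by a virtual class $\mu_\eta(f)$ on the
fiber product $X^r_Y=X\times_Y\cdots\times_Y X$.
Our main result is the equality
\begin{equation}
\label{main}
\mu_\eta(f)=\sum_{\pi}\ \iota_{\pi*}\,\delta_\pi^!
\Big(\prod_{J\in\pi}R_{\eta_J}\big(c(f)\big)\Big)
\ \ \in A_*(X^r_Y).
\end{equation}
The sum is over the partitions $\pi$ of $\{1,\ldots,r\}$, and
$c(f)=c(f^*TY-TX)$. The {\em residual polynomials} $R_\eta$
have integer coefficients and depend only on $\eta$ and
$\dim Y-\dim X$. The operator $\iota_{\pi*}\delta_\pi^!$ takes one
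point of $X$ for each block of $\pi$ and requires these points to have
the same image in $Y$.

If $f$ is proper, (\ref{main}) may be pushed forward to the first
factor $X$ and then to $Y$. The resulting classes are
\begin{equation}
\label{kaz}
\sum_\pi R_{\eta_{J_1}}\prod_{J\in\pi,\ J\neq J_1}f^*f_*R_{\eta_J}
\qquad\text{and}\qquad
\sum_\pi\ \prod_{J\in\pi}f_*R_{\eta_J},
\end{equation}
where $J_1$ is the block containing $1$. The existence of formulas
of this shape is known as the Thom--Kazarian principle.
When every $Q_i$ equals $k$, they are the $r$-fold point formulas
for an arbitrary proper map.

Section \ref{state} contains the definitions and the precise
statements. The formula for two points is a case of the residual
intersection theorem. In Section \ref{two}, we put it in a form
which allows points to be added one at a time.

The general case is treated in Section \ref{general}. On a suitable
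model of the space of configurations, the virtual class
is a polynomial in Cartier divisors and diagonal classes of $Y$.
M\"obius inversion splits each divisor into parts supported where
a given set of points collide, and (\ref{main}) results from
sorting monomials. Resolution of singularities is not used.
The same argument applies with Chern classes of tautological bundles
inserted. For $Y=\Spec k$, it gives a universal formula for
tautological classes on Hilbert schemes of points
in every dimension and characteristic.

In Section \ref{local}, the polynomials $R_\eta$ are expressed by
torus localization as the connected parts of sums over monomial ideals.
Their dependence on $c(f)$ alone is proven there.

The double point formula in arbitrary characteristic is due to
Laksov [La]; see also [F, \S 9.3]. Kleiman obtained formulas for more
points by iteration [Kl1] and through the Hilbert scheme [Kl2], under
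hypotheses which control the singularities of corank at least 2.
Rim\'anyi [Ri] computed further cases for complex maps. The general
form (\ref{kaz}) was found by Kazarian [Ka], with arguments
from complex cobordism. Residue formulas for multiple points
appear in [BS]. The strongest earlier result we know is
the theorem of Ohmoto [O], who established the principle for proper
maps in characteristic 0 by means of cohomology operations on
algebraic cobordism. To our knowledge, the principle has been open in
positive characteristic. Formula (\ref{main}) also adds to the
result in characteristic 0: it holds before push-forward and without
properness, and it does so with integer coefficients.

Universality of tautological integrals was proven over $\mathbb{C}$
for surfaces in [EGL], and for geometric subsets of Hilbert schemes in
all dimensions by Rennemo [Re]. See [LT] and [N] for other
approaches. The idea of comparing the Hilbert schemes of all
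subsets of a configuration by inclusion and exclusion is due to
J. Li [Li] and Rennemo, who apply it to classes in singular
cohomology. We apply it to Cartier divisors, where supports can
be checked locally. The use of localization on Hilbert schemes to
compute Thom polynomials follows [FR] and [BS].

Two questions are not addressed. We do not decide whether the
$r$-fold point polynomials vary with the characteristic. We also
prove no transversality theorem: the formulas concern the virtual
class, which is the class of a positive cycle when the locus has the
expected dimension.

\section{\bf{The multisingularity formula}}
\label{state}
Varieties are reduced and irreducible. Chow groups have integer
coefficients, and we use the refined Gysin maps and
pseudo-divisors of [F]. The top Chern class is denoted by $e$.
Throughout, $X$ and $Y$ are nonsingular quasi-projective varieties with
$$\dim X=m\geq 1,\qquad \dim Y=q=m+\ell .$$
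We write $[r]=\{1,\ldots,r\}$.

A {\em type} of length $n$ is a closed subvariety $P$ of the
Hilbert scheme of ideals of colength $n$ in $k[[z_1,\ldots,z_m]]$
which is invariant under all changes of coordinates. Local
coordinates on $X$ identify the infinitesimal neighborhoods of
the diagonal with trivial families. Hence $P$ determines a
variety
$$P(X)\subset \Hilb^n(X)\times X$$
of pairs $(Z,x)$, with $Z$ supported at $x$. The map $P(X)\rarr X$ is
projective and Zariski locally trivial with fiber $P$.

A local algebra $Q$ of dimension $n$ and embedding dimension at most
$m$ determines a type $P_Q$: the closure of the set of ideals
with quotient isomorphic to $Q$. The surjections onto $Q$
form an open set of $\mm_Q^{\oplus m}$. So $P_Q$ is irreducible, and
\begin{equation}
\label{dimp}
\dim P_Q=m(n-1)-\dim\Aut(Q).
\end{equation}

Let $\eta=(P_1,\ldots,P_r)$ be a sequence of types of lengths
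$n_1,\ldots,n_r$, and let $n=\sum n_i$. Define
$$\Xi_\eta(X)\subset \Hilb^n(X)\times X^r$$
to be the closure of the set of points
$(Z_1\sqcup\cdots\sqcup Z_r,\,x_1,\ldots,x_r)$ for which
$(Z_i,x_i)\in P_i(X)$ and the $x_i$ are distinct. It is a variety,
projective over $X^r$. Each $x_i$ is a section of the universal
subscheme $Z$.

We now impose the condition that $f$ be constant on $Z$.
Let $Z\rarr M$ be any finite flat morphism of degree $n\geq 1$.
The scheme $Y^Z$ of maps from the fibers of $Z$ to $Y$ is
smooth over $M$ of relative dimension $nq$ [BLR, \S 7.6]. The
constant maps form a closed subscheme
$$c:M\times Y\rarr Y^Z$$
which is also smooth over $M$. So $c$ is a regular embedding of
codimension $(n-1)q$. Its normal bundle is $TY\otimes(\oh_Z/\oh_M)$.
A morphism $g:Z\rarr Y$ gives a section of $Y^Z$. Let
$M_g\subset M$ be the inverse image of the constant maps, and set
$$\kappa(Z,g)=c^!:A_*(M)\rarr A_{*-(n-1)q}(M_g).$$
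The construction commutes with base change in $M$ by
[F, Theorem 6.2]. In particular, $\kappa$ commutes with proper
push-forward.

For $M=\Xi_\eta(X)$ and $g=f|_Z$, the projection
$\pj:M_g\rarr X^r_Y$ is proper. The {\em multisingularity class} is
$$\mu_\eta(f)=\pj_*\,\kappa(Z,f)[\Xi_\eta(X)]\ \in A_*(X^r_Y).$$
This definition follows the Hilbert scheme approach of
[Kl2], [Ga], and [O]. If $M_g$ has pure codimension $(n-1)q$, then
$\kappa(Z,f)[\Xi_\eta(X)]$ is a positive cycle with support $M_g$
by [F, \S 7.1]. For a sequence of algebras we take $P_i=P_{Q_i}$.
If some $Q_i$ has embedding dimension greater than $m$, then
$\Xi_\eta(X)$ is empty and $\mu_\eta(f)=0$.

We allow one more insertion. Let $\Lambda$ be a commutative ring and
$\varphi\in\Lambda[[t]]$. For a bundle with Chern roots $t_i$,
let $\varphi$ also denote the class $\prod\varphi(t_i)$.
For a vector bundle $F$ on $X$, let $F^{[n]}$ be the
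push-forward of $F|_Z$ to $\Xi_\eta(X)$. Define
$$\mu_\eta(f,F)=\pj_*\,\kappa(Z,f)\big(\varphi(F^{[n]})\cap[\Xi_\eta(X)]\big)
\ \in A_*(X^r_Y)\otimes\Lambda .$$

For $J\subset[r]$, let $\eta_J$ be the corresponding subsequence.
For a partition $\pi$ of $[r]$, let $X^\pi$ be the product of one copy
of $X$ for each block, and let $X^\pi_Y$ be the fiber product
of these copies over $Y$. The small diagonal $Y\rarr Y^\pi$ gives a
Gysin map
$$\delta^!_\pi:A_*(X^\pi)\rarr A_*(X^\pi_Y).$$
Let $\iota_\pi:X^\pi_Y\rarr X^r_Y$ be the diagonal embedding.
In the products over $J\in\pi$ below, the factor indexed by $J$ is a
class on the $J^{th}$ copy of $X$.

\begin{tm}
\label{one}
Fix $m$, $q$, $\varphi$, and the rank of $F$. For each sequence of
types $\eta$ there is a polynomial $R_\eta$ over $\Lambda$ in the
Chern classes of three bundles such that, for all $f$ and $F$,
$$\mu_\eta(f,F)=\sum_\pi\iota_{\pi*}\,\delta_\pi^!
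\Big(\prod_{J\in\pi}R_{\eta_J}(TX,f^*TY,F)\Big).$$
\end{tm}

\begin{tm}
\label{stable}
Fix $\ell\in\Z$. For each sequence of algebras
$\eta=(Q_1,\ldots,Q_r)$ of total dimension $n$, there is a polynomial
$R_\eta\in\Z[c_1,c_2,\ldots]$, homogeneous of degree
$$d_\eta=(n-1)\ell+\sum_i\dim\Aut(Q_i),$$
such that {\rm(\ref{main})} holds for every $f$ with
$\dim Y-\dim X=\ell$.
\end{tm}

The formulas (\ref{kaz}) follow from Theorem \ref{stable}, since
Gysin maps commute with proper push-forward.

Take $Y=\Spec k$ in Theorem \ref{one}, and let the coefficients
of $\varphi$ be indeterminates. Every polynomial in the Chern classes of
$F^{[n]}$ is a linear combination of coefficients of $\varphi(F^{[n]})$.
Its push-forward from $\Xi_\eta(X)$ to $A_*(X^r)$ is therefore a universal
integral combination of diagonals carrying Chern classes of $TX$
and $F$. For projective $X$, its degree is a universal polynomial in
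the Chern numbers of $(X,F)$. This extends the part of [Re]
concerning tautological bundles to Chow groups and to all
characteristics.

\section{\bf{The formula for two points}}
\label{two}
Let $L$ be a line bundle on a scheme $M$, and let $t:L\rarr\oh_M$
be a homomorphism. The rule $l\cdot l'=t(l)\,l'$ makes
$\oh_M\oplus L$ an algebra. Its spectrum $C$ has degree 2 over $M$.
There are two sections $x_0$ and $x_1$ of $C$, which act on $L$ by $0$
and by $t$ respectively.
Let $D$ be the pseudo-divisor defined by the section $t$ of $L^\vee$.

Let $g:C\rarr Y$ be a morphism, and let $T=(gx_0)^*TY$.
Let $\Sigma\subset M$ be the inverse image of the diagonal under
$(gx_0,gx_1):M\rarr Y\times Y$, and let
$\delta:A_*(M)\rarr A_{*-q}(\Sigma)$ be the Gysin map.
Both $M_g$ and the support of $D$ are contained in $\Sigma$.

\begin{lm}
\label{res}
As maps from $A_*(M)$ to $A_*(\Sigma)$,
$$\kappa(C,g)=\delta+\sum_{j=1}^q c_{q-j}(T)\,(-D)^j.$$
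If $t=0$, then $\Sigma=M$ and both sides equal $e(T\otimes L)$.
\end{lm}

\bpf
Suppose first $t=0$. Then $Y^C$ is the total space of $TY\otimes L$
over $M\times Y$, and the constant maps form the zero section.
So the left side is $e(T\otimes L)$. On the right,
$\delta=c_q(T)$ and $-D=c_1(L)$, so the sum is $e(T\otimes L)$ as well.

In general, it suffices to evaluate both sides on $[M]$ when $M$ is a
variety. We may then assume that $D$ is an effective Cartier
divisor and $L=\oh(-D)$. Locally on $M$, the map $g$ has image in an
affine open set of $Y$, and $L$ has a generator $\epsilon$. For a function
$a$ on that open set, write
$$g^*a=a(gx_0)+b_a\,\epsilon .$$
The ideal of $M_g$ is generated by the $b_a$. The ideal of $\Sigma$ is
generated by the differences
$a(gx_1)-a(gx_0)=b_a\,t(\epsilon)$. Hence $M_g$ is the residual scheme
to $D$ in $\Sigma$. By the residual intersection theorem
[F, Theorem 9.2],
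$$\delta[M]=\big\{c(T)\cap s(D,M)\big\}+
\big\{c(T\otimes L)\cap s(M_g,M)\big\},$$
where the braces select the part of dimension $\dim M-q$.
The normal bundle of the constant maps restricts to $T\otimes L$
on $M_g$, so the second term is $\kappa(C,g)[M]$. Since
$s(D,M)=-\sum_{j\geq1}(-D)^j$, the Lemma follows.
\epf

Now let $Z\subset Z'$ be finite and flat over $M$ of degrees $n\geq 1$ and
$n+1$. The ideal $L$ of $Z$ in $Z'$ is a line bundle on $M$.
Suppose $x$ is a section of $Z'$ whose ideal annihilates $L$.
Evaluation at $x$ gives $t:L\rarr\oh_M$. The subalgebra
\begin{equation}
\label{push}
\oh_M\oplus L=\oh_{Z'}\times_{\oh_Z}\oh_M\ \subset\ \oh_{Z'}
\end{equation}
is the algebra of the scheme $C$ above. The map $Z'\rarr C$ carries
$Z$ to $x_0$ and $x$ to $x_1$.

\begin{lm}
\label{add}
Let $g:Z'\rarr Y$ be a morphism. Over the locus where $g|_Z$ is
constant, $g$ factors through a morphism $\overline{g}:C\rarr Y$, and
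$$\kappa(Z',g)=\kappa(C,\overline{g})\circ\kappa(Z,g|_Z).$$
\end{lm}

\bpf
The description (\ref{push}) is preserved by base change. Every
finite subset of $Y$ lies in an affine open set. It follows that
$$Y^C=Y^{Z'}\times_{Y^Z}(M\times Y).$$
Since $Y^C$ is smooth over $M$ of relative dimension $2q$, its
embedding in $Y^{Z'}$ is regular of codimension $(n-1)q$. This is also the
codimension of $M\times Y$ in $Y^Z$, so the two embeddings
define the same Gysin map [F, Theorem 6.2]. The Lemma is
the functoriality of Gysin maps [F, Theorem 6.5] for
$M\times Y\subset Y^C\subset Y^{Z'}$.
\epf

For $\eta=(k,k)$, the variety $\Xi_\eta(X)$ is the blow-up of
$X\times X$ along the diagonal, and $D$ is the exceptional divisor.
Lemma \ref{res} yields (\ref{main}) with $R_{(k)}=1$ and
$R_{(k,k)}=-c_\ell$. This is the double point formula.

\section{\bf{Proof of Theorem \ref{one}}}
\label{general}
The first constructions are needed in families. By a {\em family} we mean
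a smooth morphism $\X\rarr B$ of nonsingular quasi-projective
varieties whose nonempty fibers are irreducible of dimension $m$.
Products and Hilbert schemes are taken over $B$. The definition of
$P(\X)$ carries over without change.

\subsection{Models}
On $P_i(\X)$, the ideal of $x_i$ in $\oh_{Z_i}$ is a vector bundle of
rank $n_i-1$. Let $\widetilde{P}_i(\X)$ be its bundle of complete flags.
For nonempty $S\subset[r]$, let
$$U_S\subset\prod_{i\in S}\widetilde{P}_i(\X)$$
be the open set where the points $x_i$ are distinct.

Let $I\subset S$ be nonempty with largest element $i$. Over $U_S$ there
are subschemes
$$Z_I=\bigsqcup_{j\in I}Z_j\ \ \supset\ \
Z^0_I=x_i\ \sqcup\bigsqcup_{j\in I,\ j\neq i}Z_j .$$
The ideal $N_I$ of $Z_I^0$ in $Z_I$ is the ideal of $x_i$ in $Z_i$, so
it carries a complete flag. Let $\Gamma_I\subset\X\times\X^I$ be
defined by the $n^{th}$ power of the product of the ideals of the
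sections $x_j$, $j\in I$. It is finite over $\X^I$ and contains $Z_I$.
Let $K_I\rarr\X^I$ be the projective scheme which parameterizes
a pair of subschemes $Z^0\subset Z$ of a fiber of $\Gamma_I$, of the
same lengths as $Z_I^0\subset Z_I$, together with a complete flag of
subspaces in the ideal of $Z^0$ in $Z$.

Define $M_S$ to be the closure of $U_S$ in the fiber product over $\X^S$
of the pull-backs of all the $K_I$. It is a variety, projective
over $\X^S$, and it maps onto $M_I$ for every nonempty $I\subset S$. We
suppress pull-backs along these maps. The families $Z_I$ and $Z_I^0$, the bundles
$N_I$, and their flags extend to $M_S$. So do the closed conditions
$Z_{I\setminus i}\subset Z_I^0$ and $x_i\in Z^0_I$.

Let $L^I_0$ be the ideal of $Z_{I\setminus i}$ in $Z^0_I$, and let
$L^I_1,\ldots,L^I_{n_i-1}$ be the graded pieces of the flag in $N_I$.
These are line bundles on $M_I$, and $L_0^{\{i\}}=\oh$.
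Over $U_I$, the bundle $L^I_a$ is identified with $L_a^{\{i\}}$.
The identification determines a Cartier divisor $D^I_a$ on $M_I$ with
$$L^I_a=L_a^{\{i\}}(-D^I_a).$$
The ideal of $x_i$ annihilates $L^I_0$, since it does so generically.
For $a=0$ the identification is evaluation at $x_i$. So $D^I_0$ is
the divisor which appears in Lemma \ref{res} for the pair
$Z_{I\setminus i}\subset Z^0_I$. Finally, define Cartier divisors
$$d^I_a=\sum_{i\in I'\subset I}(-1)^{|I\setminus I'|}\,D^{I'}_a .$$
As $D_a^{\{i\}}=0$, M\"obius inversion gives
\begin{equation}
\label{mob}
D^I_a=\sum_{i\in I'\subset I,\ |I'|\geq 2}d^{I'}_a .
\end{equation}

\begin{lm}
\label{supp}
The divisor $d^I_a$ is supported over the small diagonal of $\X^I$.
\end{lm}

\bpf
Consider a point of $M_I$ at which the set
$H=\{j\in I\ |\ x_j=x_i\}$ is not all of $I$. In a neighborhood of
the point, the sections indexed by $H$ are disjoint from those
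indexed by $I\setminus H$. Let $i\in I'\subset I$. Then $Z_{I'}$ is the
disjoint union of two flat families, one supported along each group of sections.
The family along $H$ equals $Z_{I'\cap H}$ generically. Hence it
equals $Z_{I'\cap H}$ on the whole neighborhood, as $M_I$ is a variety and
the Hilbert scheme is separated. The same holds for $Z^0_{I'}$ and
$Z_{I'\setminus i}$. The ideals $N_{I'}$ and $L_0^{I'}$ vanish along the other
group, so they are identified with $N_{I'\cap H}$ and $L_0^{I'\cap H}$. The
flags agree since they agree generically. Therefore
$$D^{I'}_a=D_a^{I'\cap H}$$
near the point. Choose $j\in I\setminus H$. The terms of $d^I_a$
indexed by $I'$ and $I'\cup\{j\}$ cancel.
\epf

We regard $d^I_a$ as a pseudo-divisor with support the inverse image
of the small diagonal. Let $\lambda_{i,a}=c_1(L^{\{i\}}_a)$, so
$\lambda_{i,0}=0$. A monomial $u$ in the $\lambda_{i,a}$ and the $d^I_a$, with all
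indices in $S$, determines a partition of $S$: the finest one
such that $I$ lies in a block whenever some $d^I_a$ divides $u$.
We call $u$ {\em connected} on $S$ if there is a single block. In that
case $u\cap[M_S]$ is defined as a class on the part of $M_S$ over the small
diagonal $\X\subset\X^S$. Denote its push-forward by
$$\gamma_u(\X/B)\in A^*(\X).$$

\begin{pr}
\label{univ}
For each connected monomial $u$, there is a homogeneous polynomial
with integer coefficients whose value on the Chern classes of $TX$
is $\gamma_u(X/k)$ for all $X$ of dimension $m$.
\end{pr}

\bpf
By Lemma \ref{nat} of the Appendix, it suffices to show that $\gamma_u$
commutes with smooth base change and with \'etale morphisms of
families over $B$.

Closure commutes with flat pull-back, and smooth morphisms preserve
reducedness. So $M_S$, with its bundles and divisors, commutes with
smooth base change.

Let $h:\X'\rarr\X$ be \'etale over $B$. Let $\Omega\subset(\X')^S$ be
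the set of tuples for which $h(x_i)=h(x_j)$ implies $x_i=x_j$.
It is open, because the diagonal is open and closed in
$\X'\times_\X\X'$. Over $\Omega$, the scheme $\Gamma'_I$ is an open and closed
subscheme of the inverse image of $\Gamma_I$. So it is \'etale over the
pull-back of $\Gamma_I$ to $\Omega$. The map is also bijective on
geometric points, and hence is an isomorphism. It follows that
$K'_I$ and $U'_S$ are the pull-backs of $K_I$ and $U_S$ over $\Omega$.
Taking closures,
$$M'_S|_\Omega=M_S\times_{\X^S}\Omega,$$
compatibly with the bundles and divisors. The inverse image in
$\Omega$ of the small diagonal of $\X^S$ is the small diagonal $\X'$.
Intersection with pseudo-divisors and proper push-forward commute with flat
pull-back. Thus $\gamma_u(\X'/B)=h^*\gamma_u(\X/B)$.
\epf

\subsection{The virtual class on the model}
From now on $B=\Spec k$ and $M=M_{[r]}$. Fix integral polynomials
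$\omega_i$ in the $\lambda_{i,a}$, of degree equal to the fiber dimension of
$\widetilde{P}_i(X)\rarr P_i(X)$, which have degree 1 on the fibers.
The map $M\rarr\Xi_\eta(X)$ is proper, and is generically a product of flag
bundles. It therefore carries $\prod\omega_i\cap[M]$ to $[\Xi_\eta(X)]$.

For $S\subset[r]$, we define a formal expression $\Theta_S$. Its variables
are the $\lambda_{i,a}$, the $d^I_a$, symbols $\delta_i$, and the Chern classes
of bundles $T$ and $F_i$. For $i\in S$, put
$$D_{i,a}=\sum_{I\subset S,\ \max I=i,\ |I|\geq 2}d^I_a,
\qquad \xi_{i,a}=\lambda_{i,a}-D_{i,a}.$$
A tensor product with $\xi$ will mean the product with a line bundle
of first Chern class $\xi$. Set
\begin{multline*}
\Theta_S=\prod_{i\in S}\Bigg[\ \omega_i\,
\Big(\delta_i+\sum_{j=1}^q c_{q-j}(T)(-D_{i,0})^j\Big)\\
\cdot\prod_{a=1}^{n_i-1}e(T\otimes\xi_{i,a})
\prod_{a=0}^{n_i-1}\varphi(F_i\otimes\xi_{i,a})\Bigg].
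\end{multline*}

Let $\Theta_{[r]}$ act on $A_*(M)$ as follows. Take $T=(fx_1)^*TY$ and
$F_i=x_i^*F$. Let $\delta_1$ be the identity. For $i\geq2$, let $\delta_i$ be
the Gysin map of the diagonal of $Y$ along $(fx_1,fx_i)$.
All these operators commute [F, \S\S 2.4, 6.3, 6.4], and only finitely
many monomials act nontrivially.

Let $M^{(i)}\subset M$ be the locus where $f(x_1)=\cdots=f(x_i)$. For each
$i\geq 2$, every monomial of $\Theta_{[r]}$ contains either $\delta_i$ or
some $d^I_0$ with $\max I=i$. By Lemma \ref{supp}, such a factor maps
$A_*(M^{(i-1)})$ to $A_*(M^{(i)})$. So every monomial takes $[M]$ to a
class on $M^{(r)}$, which is proper over $X^r_Y$.

\begin{pr}
\label{theta}
$\ \mu_\eta(f,F)=\pj_*\big(\Theta_{[r]}\cap[M]\big)$.
\end{pr}

\bpf
Over $M$ there is a chain of flat families
$$x_1=Z^0_{[1]}\subset Z_{[1]}\subset Z^0_{[2]}\subset Z_{[2]}
\subset\cdots\subset Z_{[r]}=Z .$$
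Over the function field of $M$, the ideal $N_{[i]}$ is nilpotent and is
supported at the rational point $x_i$. Choose a composition
series of it by ideals. After a projective birational
modification of $M$, the series extends to a filtration by
subbundles. The subbundles are nilpotent ideals, and the quotients are
annihilated by the ideal of $x_i$, since these are closed conditions.
By the projection formula, we may compute on the modification.

The chain is now refined to one in which the degree grows by 1 at each
step. Apply Lemmas \ref{add} and \ref{res} to the steps in order.
The constant value of $f$ is always $f(x_1)$. By (\ref{mob}), the step
$Z_{[i-1]}\subset Z^0_{[i]}$ contributes
$$\delta_i+\sum_{j=1}^qc_{q-j}(T)(-D_{i,0})^j .$$
In each step between $Z^0_{[i]}$ and $Z_{[i]}$ the map $t$ is zero.
These steps together contribute $e(T\otimes N_{[i]})$. Using instead the flag
which $N_{[i]}$ carries on $M$, this class is
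$\prod_{a\geq1}e(T\otimes\xi_{i,a})$.

The refined chain also filters $F^{[n]}$, with quotients $F_i\otimes L$
as $L$ runs over the ideals of the steps. So in $K$-theory,
$$F^{[n]}=\sum_iF_i\otimes\big(L_0^{[i]}+N_{[i]}\big).$$
Hence $\varphi(F^{[n]})$ is the product of the $\varphi(F_i\otimes\xi_{i,a})$.
The factors $\omega_i$ account for the passage from $\Xi_\eta(X)$ to $M$.
\epf

\subsection{Sorting the monomials}
Let $\Theta_S^{\rm conn}$ be the sum of the terms of $\Theta_S$
which are connected on $S$. Let $\pi$ be a partition of $[r]$. If we set
$d^I_a=0$ whenever $I$ is not contained in a block of $\pi$,
then $\Theta_{[r]}$ becomes $\prod_{J\in\pi}\Theta_J$.
Comparing the terms whose partition is exactly $\pi$ gives
\begin{equation}
\label{cum}
\Theta_{[r]}=\sum_\pi\ \prod_{J\in\pi}\Theta^{\rm conn}_J .
\end{equation}
For $i=\min J$, the sum $D_{i,0}$ in $\Theta_J$ is empty. So
$\Theta_J^{\rm conn}$ is divisible by $\delta_{\min J}$.

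Define $R_{\eta_J}$ from $\Theta^{\rm conn}_J/\delta_{\min J}$ by the
following substitutions. Replace each remaining $\delta_i$ by $c_q(T)$
and each $F_i$ by $F$. Replace each connected monomial $u$ by the
polynomial of Proposition \ref{univ}. Discard the terms of degree greater than $m$.
The result is a polynomial in the Chern classes of $TX$, $T$, and $F$
which depends only on the sequence $\eta_J$ and the fixed data.

We evaluate a monomial in the $\pi$-term of (\ref{cum}). It is a product
of Chern classes of $T$ and the $F_i$, some of the $\delta_i$, and
connected monomials $u_J$, one on each block. Apply the $u_J$ first.
The map
$$M\rarr\prod_{J\in\pi}M_J$$
is proper and birational. By the projection formula, the class
$\prod u_J\cap[M]$ pushes forward to the external product of the classes
$\gamma_{u_J}(X/k)$ on the diagonal $X^\pi\subset X^r$.

The remaining operators are defined on $X^r$, so they may be applied
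after this push-forward. The operators $\delta_{\min J}$ compose to
$\delta^!_\pi$ and bring the class to $X^\pi_Y$. On $X^\pi_Y$, every map
$(fx_1,fx_i)$ factors through the diagonal of $Y$. Each remaining $\delta_i$
therefore acts by $c_q(T)$. Moreover, $T$ is the pull-back of $f^*TY$ from
any factor of $X^\pi_Y$, and $F_i$ is the pull-back of $F$ from the factor of the
block containing $i$. Summing over monomials, the $\pi$-term of (\ref{cum})
contributes
$$\iota_{\pi*}\,\delta^!_\pi\Big(\prod_{J\in\pi}R_{\eta_J}(TX,f^*TY,F)\Big).$$
Together with Proposition \ref{theta}, this proves Theorem \ref{one}.

\section{\bf{The residual polynomials}}
\label{local}
Let $\eta$ now be a sequence of algebras, and let $\varphi=1$. Fix
$\ell$. Let $V=k^m$ and $W=k^{m+\ell}$ be representations of a torus $\T$ of
rank $2m+\ell$, with independent weights $t_1,\ldots,t_m$ and
$s_1,\ldots,s_{m+\ell}$. The fixed points of $\Xi_\eta(V)$ are finite
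in number: they are monomial subschemes $Z$, with all $x_i=0$. By the localization theorem
[EG2, Theorem 1], there are unique $\epsilon_Z\in\Q(t)$ with
$$[\Xi_\eta(V)]=\sum_Z\epsilon_Z\,[Z]$$
in the localized equivariant Chow group. Define
$$I_\eta=\sum_Z\epsilon_Z\ e(W\otimes\oh_Z)\ \in\Q(t,s).$$

\begin{tm}
\label{loc}
For all $m\geq\max(1,-\ell)$, the polynomials of Theorem \ref{stable} satisfy
$$I_\eta=\sum_\pi\ \prod_{J\in\pi}
\left(\frac{e(W)}{e(V)}\ R_{\eta_J}\big(c(W-V)\big)\right).$$
\end{tm}

For large $m$, the classes $c_j(W-V)$ with $j\leq d_\eta$ are
algebraically independent. So Theorem \ref{loc} determines $R_\eta$
recursively. In particular, the polynomials of Theorem \ref{stable} are
unique and do not depend on the order of the $Q_i$.
We prove Theorems \ref{stable} and \ref{loc} together.

\begin{lm}
\label{fib}
Let $a:X\rarr A$ be a Zariski locally trivial fibration with
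nonsingular base and nonsingular fiber $X_0$ of positive dimension. Let
$\Xi_\eta(X/A)$ be the associated fibration with fiber $\Xi_\eta(X_0)$.
Then
$$\kappa(Z,a)\,[\Xi_\eta(X)]=[\Xi_\eta(X/A)].$$
\end{lm}

\bpf
It suffices to show that the locus in $\Xi_\eta(X)$ where $a|_Z$ is constant is
the scheme $\Xi_\eta(X/A)$, regularly embedded in codimension
$(n-1)\dim A$. This is local on $A$, so assume $X=X_0\times A$.

The locus lies in the open set $U$ where $Z\rarr X_0$ is a closed
embedding. A subscheme in $U$ is the graph of a map to $A$ from a subscheme
$Z_0\subset X_0$, and $Z\cong Z_0$. The scheme $A^{Z_0}$ of such maps is smooth
over $\Xi_\eta(X_0)$. So it is reduced, and its points with
$Z_0\cong\bigsqcup\Spec Q_i$ are dense. It follows that the part of
$\Xi_\eta(X)$ in $U$ is exactly $A^{Z_0}$. Under this identification, the locus
in question is the subscheme $\Xi_\eta(X_0)\times A$ of constant maps.
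\epf

The Lemma has two consequences. First, the constant maps to $Y\times A$ are
cut out by the conditions for $A$ and for $Y$ in succession. Hence
\begin{equation}
\label{prod}
\mu_\eta(f\times{\rm id}_A)=\mu_\eta(f)\times[A].
\end{equation}

For the second, let $A=(\proj^N)^{2m+\ell}\times A'$ with $A'$
nonsingular and quasi-projective. Use the same letters $V$ and $W$ for the split bundles on $A$
whose Chern roots $t_i$, $s_j$ are the hyperplane classes of the factors
$\proj^N$. Let $X$ and $Y$ be their total spaces, and let $f$ be the zero
map. Then $X^r_Y$ is the total space of $V^{\oplus r}$, so its Chow group is
$A^*(A)$.

The maps $Z\rarr Y$ which are constant over $A$ form the vector bundle
$W\otimes\oh_Z$. The constant maps are the subbundle $W$, and $f$ is the zero
section. By Lemma \ref{fib}, $\mu_\eta(f)$ is the push-forward of
$$e\big((W\otimes\oh_Z)/W\big)\cap[\Xi_\eta(X/A)].$$
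This is the image in $A^*(A)$ of the corresponding equivariant class in
$A^\T_*(V^r)=\Z[t,s]$, see [EG1]. The origin of $V^r$ has class $e(V)^r$.
So by localization, the equivariant class is $e(V)^rI_\eta/e(W)$. In
particular, this expression is a polynomial.

Write $R^{M}_\eta(TX,T)$ for the polynomial of Theorem \ref{one} when
the source has dimension $M$ and the target has dimension $M+\ell$.
We take $M$ to be at least the embedding dimension of every $Q_i$.
The construction and (\ref{dimp}) show that $R^M_\eta$ is homogeneous of degree
$$M-\dim\Xi_\eta+(n-1)(M+\ell)=d_\eta .$$
For the map $f$ above, the excess intersection formula gives
$\delta_\pi^![X^\pi]=e(W)^{|\pi|-1}\cap[X^\pi_Y]$, and $\iota_{\pi*}$ is
multiplication by $e(V)^{r-|\pi|}$. With $M=m+\dim A$, Theorem \ref{one}
reads:
\begin{multline}
\label{test}
\frac{e(V)^r\,I_\eta}{e(W)}=\sum_\pi e(V)^{r-|\pi|}\,e(W)^{|\pi|-1}\\
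\cdot\prod_{J\in\pi}R^M_{\eta_J}(TA+V,\ TA+W)
\end{multline}
in $A^*(A)$. The same holds for every subsequence of $\eta$.

Choose $d\geq1$ which bounds all the $d_{\eta_J}$ and all the embedding
dimensions. Choose $m$ with $m\geq d$ and $m+\ell\geq d$, and then
$N\geq d+rm$. Take
$$A'=(\proj^d)^d\times\aff^b,\qquad b\geq 0 .$$
In degrees at most $N$, the ring $A^*(A)$ agrees with
$\Z[t,s]\otimes A^*(A')$, in which $e(V)$ is not a zero divisor. The term of
(\ref{test}) with one block is $e(V)^{r-1}R^M_\eta$. By induction on $r$,
we conclude that
\begin{equation}
\label{rho}
R^M_{\eta_J}(TA+V,\ TA+W)=\rho_J(t,s)
\end{equation}
for polynomials $\rho_J\in\Z[t,s]$ which do not depend on $b$.

Let $p_j$ denote the $j^{th}$ power sum of Chern roots. The classes
$p_j(V)$, $p_j(W)$, and $p_j(TA')$ satisfy no relation of degree at most $d$ in
$A^*(A)\otimes\Q$. Since
$$p_j(TA)=(N+1)\big(p_j(V)+p_j(W)\big)+p_j(TA'),$$
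the same is true of $p_j(V)$, $p_j(W)$, and $p_j(TA)$. The right side
of (\ref{rho}) does not involve $TA'$. So the expression
$R^M_{\eta_J}(G+V,G+W)$, as a polynomial in the Chern classes of three
independent formal bundles, does not involve $G$. Comparing $G=0$ with $G=-V$,
$$R^M_{\eta_J}(V,W)=R^M_{\eta_J}(0,W-V).$$
The right side is an integral polynomial $R_{\eta_J}$ in $c(W-V)$. Its value is
$\rho_J$, so it does not depend on $b$.

Thus (\ref{main}) holds with the same polynomials for all $f$ whose source
has sufficiently large dimension. For any other $f$, apply
this to $f\times{\rm id}_{\aff^b}$ with $b$ large. By (\ref{prod}), both sides
of (\ref{main}) are pulled back from $X^r_Y$ to $X_Y^r\times\aff^b$, and the
pull-back is an isomorphism on Chow groups. Hence (\ref{main}) holds for $f$.

Finally, (\ref{test}) now holds for every $m$ and $N$ with
$R_{\eta_J}(c(W-V))$ in place of $R^M_{\eta_J}$. Letting $N$ grow gives the
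identity of Theorem \ref{loc}. That identity shows that the polynomial attached to
a sequence does not depend on the choices above, or on the longer sequence
in which it was placed. Theorems \ref{stable} and \ref{loc} are proven.

As a check, let $m=1$ and $\eta=(k,k)$. Then $\Xi_\eta(V)=\aff^2$ has one
fixed point, and $I_\eta=t^{-2}\prod_js_j(s_j-t)$. Theorem \ref{loc} gives
$$R_{(k,k)}=\frac{\prod_j(s_j-t)-\prod_js_j}{t}=-c_\ell(W-V),$$
in agreement with Section \ref{two}.

\appendix

\section{\bf{Natural classes of families}}
Families are as in Section \ref{general}. The first half of the proof below
is the argument of Totaro [T] for characteristic classes. The second half
uses an affine bundle in the manner of Jouanolou [J].

\begin{lm}
\label{nat}
Suppose a class $\gamma(\X/B)\in A^d(\X)$ is assigned to every family, compatibly
with smooth base change and with \'etale morphisms of families over $B$.
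Then there is an integral polynomial $\Phi$, homogeneous of degree $d$, such that
$$\gamma(X/k)=\Phi\big(c_1(TX),\ldots,c_m(TX)\big)$$
for all nonsingular quasi-projective $X$ of dimension $m$.
\end{lm}

\bpf
For a vector bundle $E\rarr B$ of rank $m$, let $\theta(E)\in A^d(B)$ be the
restriction of $\gamma(E/B)$ to the zero section. Then $\theta$ commutes with
smooth pull-back. Let $N=m+d$, and let $\mathcal{Q}$ be the universal bundle on
the Grassmannian $\mathbb{G}$ of rank $m$ quotients of $k^N$. The Chern classes
of $\mathcal{Q}$ generate $A^*(\mathbb{G})$, so $\theta(\mathcal{Q})=\Phi(c(\mathcal{Q}))$ for some $\Phi$.

For any $E$, let $B'$ be the open set of surjections in the bundle
${\rm Hom}(\oh^N,E)$. Its complement has codimension $d+1$, so
$A^d(B)=A^d(B')$. Also, $B'$ is the scheme of isomorphisms between $\mathcal{Q}$ and $E$ over
$B\times\mathbb{G}$. So it is smooth over both factors, and $E$ and $\mathcal{Q}$ become
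isomorphic on it. Hence $\theta(E)=\Phi(c(E))$.

Now embed $X$ in a projective space. Let $H$ be the space of linear forms and
$\mathcal{L}=\oh_X(1)$. There are surjections of bundles
$$H\otimes\oh_X\rarr\mathcal{L},\qquad \mathcal{K}\rarr\Omega_X\otimes\mathcal{L},$$
where $\mathcal{K}$ is the kernel of the first. Let $\nu:B\rarr X$ parameterize
triples $(x,\alpha,\beta)$, where $\alpha$ and $\beta$ are splittings of the two
surjections at $x$. Then $B$ is a torsor under a vector bundle. It is the
complement of a hyperplane subbundle in a projective bundle over $X$, so
$\nu^*$ is an isomorphism on Chow groups.

For $y\in X$ and $(x,\alpha,\beta)\in B$, define a vector in $T_xX$ by
$$w\ \longmapsto\ \frac{\beta(w\otimes l)(y)}{\alpha(l)(y)},
\qquad w\in\Omega_{X,x},$$
where $l$ is any nonzero element of $\mathcal{L}_x$. This is a rational map
$h$ from $X\times B$ to $\nu^*TX$ over $B$. At $y=x$ it is defined, it
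has value $0$, and its differential in $y$ is the identity. So $h$ is \'etale on an open
set $\mathcal{U}\subset X\times B$ containing the graph of $\nu$, and it carries the graph
to the zero section.

By the hypothesis, $\gamma(\mathcal{U}/B)$ is the pull-back of $\gamma(X/k)$, and it is also
the pull-back of $\gamma(\nu^*TX/B)$. Restriction to the graph gives
$$\nu^*\gamma(X/k)=\theta(\nu^*TX)=\nu^*\Phi(c(TX)).$$
The Lemma follows since $\nu^*$ is injective.
\epf

\end{document}
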